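# Branched covers of projective space of small degree are weighted complete intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth complex branched cover of $\mathbb P^n$ of degree $d$ is a weighted complete intersection when $n\ge 2d\log_2 d$. The bound does not depend on the degree of the branch divisor. For $d=5$ we obtain the optimal bound $n\ge7$ and a classification. We also show that splitting of the Tschirnhausen bundles of all smooth quintic covers of $\mathbb P^6$ is equivalent to splitting of all rank two bundles on $\mathbb P^6$.

## 1. Introduction

We work over $\mathbb C$. A *cover* is a finite surjective morphism $f:X\to\mathbb P^n$ of degree $d\ge2$, with $X$ integral. Put $\mathcal O_X(1)=f^*\mathcal O(1)$ and
$$\mathcal A=f_*\mathcal O_X,\qquad S=\mathbb C[x_0,\dots,x_n],\qquad R=\bigoplus_k H^0(X,\mathcal O_X(k)),\qquad \bar R=R/(x_0,\dots,x_n)R.$$
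We call $f$ a *weighted complete intersection* if, as a graded $S$-algebra,
$$R\cong S[y_1,\dots,y_e]/(F_1,\dots,F_e),$$
where $\deg y_i=w_i>0$ and the $F_j$ form a homogeneous regular sequence. Then $X$ is a complete intersection in $\mathbb P(1^{n+1},w_1,\dots,w_e)$ and $f$ is the projection. Moreover $\mathcal A$, and hence the Tschirnhausen bundle $(\mathcal A/\mathcal O)^\vee$, *splits*: it is a sum of line bundles.

### The problem and previous results

Hartshorne [Ha, Theorem 3.3] proved that a smooth subvariety of projective space of degree $d$ is a complete intersection if its dimension $n$ is large in terms of $d$. Barth and Van de Ven gave a bound quadratic in $d$, and Park [Pa] gave one of order $d^{3/2}$. Fedorov [Fe] recently proved the Barth–Ionescu conjecture: $n\ge d+1$ suffices, with the single exception of $\mathrm{Gr}(2,5)$.

Lazarsfeld [La] showed that smooth covers of small degree behave topologically in the same way: $H^i(\mathbb P^n,\mathbb C)\cong H^i(X,\mathbb C)$ for $i\le n+1-d$. This leads to the following problem.

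> Is every smooth cover of $\mathbb P^n$ of degree $d$ a weighted complete intersection, once $n$ is large in terms of $d$ alone? Does $\mathcal A$ at least split?

The case $d=2$ is classical. Lazarsfeld [La] settled $d=3$, for $n\ge4$. Casnati [C2] studied $d=4$, $n\ge5$, using the cubic resolvent, and I claim nothing new for $d\le4$. To my knowledge both questions were open for every $d\ge5$.

The results on subvarieties apply only when $\mathcal O_X(1)$ is very ample. Covers with fixed $d$ and $n$ form an unbounded family and are usually of general type, so the boundedness and Fano arguments used for subvarieties are unavailable.

### New results

Call a finite-dimensional $\mathbb C$-algebra a *c.i. algebra* if its local factors are complete intersections. Let $\tau(d)$ be the maximum of $\dim\operatorname{Aut}A$ over c.i. algebras of dimension $d$. We will see that
$$d-1\le\tau(d)\le(d-1)\lfloor\log_2d\rfloor,\qquad \tau(3)=2,\qquad\tau(5)=5.$$

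**Theorem A.** *Let $f:X\to\mathbb P^n$ be a cover of degree $d$, with $X$ smooth or, more generally, a local complete intersection. Suppose $n\ge2\tau(d)+2$; this holds if $n\ge2d\log_2d$. Then $f$ is a weighted complete intersection with $e\le\log_2d$. In particular $\mathcal A$ splits.*

**Theorem B.** *If $X$ is smooth and $d$ is prime, then $n\ge\tau(d)+2$ suffices. In particular, for $n\ge7$ every smooth quintic cover of $\mathbb P^n$ is, for some $k\ge1$, one of the following:*

1. *a hypersurface of degree $5k$ in $\mathbb P(1^{n+1},k)$;*
2. *a complete intersection of degrees $5k,6k$ in $\mathbb P(1^{n+1},2k,3k)$.*

*Both types occur for all $n$ and $k$. The statement is false for $n=6$.*

For a rank two bundle $V$, write $V_{2j}=\operatorname{Sym}^{2j}V\otimes(\det V)^{-j}$. In Section 6 we attach to an integer $m$ and a section $s\in H^0(V_6(m))$ a finite flat morphism $X(V,m,s)\to\mathbb P^n$ of degree five.

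**Theorem C.**

1. *For $n\ge6$, every smooth quintic cover of $\mathbb P^n$ is some $X(V,m,s)$.*
2. *For $n\le6$, any $V$, $m\gg0$ and $s$ general, $X(V,m,s)$ is a smooth quintic cover.*
3. *The bundle $\mathcal A$ splits for all smooth quintic covers of $\mathbb P^6$ if and only if all rank two bundles on $\mathbb P^6$ split.*

Thus extending the splitting in Theorem B by one dimension is exactly the classical rank two splitting problem on $\mathbb P^6$. I do not know whether the logarithm in Theorem A can be removed.

### Method

Our argument has a parallel in O'Dorney's treatment [OD] of Bhargava's parametrization of quintic rings [Bh]. He encodes a ring, over a base whose modules need not be free, by coordinate-free tensors. He then shows that maximality excludes certain "very degenerate" fibres, and that their absence forces the ring to have a unique resolvent [OD, §4].

We work over $\mathbb P^n$ and in every degree, using the multiplication tensor itself. The very degenerate algebras all have an $\mathrm{SL}_2$ of automorphisms. Smoothness of $X$ excludes every fibre with such symmetry, by Schulze's solvability theorem. Along the locus of the most degenerate fibre, $\mathcal A$ therefore acquires a flag. Bogomolov's inequality turns this flag into a splitting on all of $\mathbb P^n$. In Theorem C we use O'Dorney's twisted form of the resolvent directly.

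## 2. The most degenerate fibre

**Lemma 1.** *Let $A$ be a c.i. algebra of dimension $d$, and let $H=(\operatorname{Aut}A)^\circ$.*

1. *$H$ is solvable.*
2. *$\dim H\le(d-1)\lfloor\log_2d\rfloor$.*
3. *If $A$ is local and $d$ is prime, every torus in $H$ has dimension at most one.*

*Proof.* The group $H$ is the product of the corresponding groups of the local factors. So assume $A$ is local, with maximal ideal $\mathfrak m$.

Part (1) is Schulze's theorem [Sc, Corollary 2], conjectured by Halperin; see also [Pe].

For (2), a minimal presentation of $A$ has $e$ variables and $e$ equations of order at least two, so $d\ge2^e$. An element of $\operatorname{Lie}H$ is determined by the images in $\mathfrak m$ of the $e$ generators. Hence $\dim H\le e(d-1)$.

For (3), suppose $H$ contains a torus of dimension two. It acts faithfully on $\mathfrak m/\mathfrak m^2$, so it has two independent weights there. Choose a one-parameter subgroup that kills exactly one of these two weights. This grades $A$ by $\mathbb Z$. There are minimal generators $u_1,\dots,u_a$ of degree zero and $y_1,\dots,y_b$ of nonzero degrees $w_i$, with $a,b\ge1$.

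The ideal of relations in $\mathbb C[[u,y]]$ is generated by a regular sequence of homogeneous polynomials. Let $p_1,\dots,p_s$ be those of degree zero, and let $B$ be the quotient of $\mathbb C[[u,y]]$ by the others. Then $B$ is Cohen–Macaulay with system of parameters $p_1,\dots,p_s$. So it is free of rank $d$ over $\Lambda=\mathbb C[[p_1,\dots,p_s]]$.

The derivation $\sum w_iy_i\,\partial/\partial y_i$ acts $\Lambda$-linearly on $B$, so it has finitely many eigenvalues. It multiplies $y_i^k$ by $kw_i$. Hence every $y_i$ is nilpotent in $B$. The relations of nonzero degree lie in $(y)$. Thus $\mathfrak p=(y)$ is the unique minimal prime of $B$, and $B/\mathfrak p=\mathbb C[[u]]$. This last ring is also free over $\Lambda$, so
$$d=\operatorname{length}(B_{\mathfrak p})\cdot\operatorname{rank}_\Lambda\mathbb C[[u]]=\operatorname{length}(B_{\mathfrak p})\cdot\dim A/(y).$$
Since $1<\dim A/(y)<d$, the integer $d$ is not prime. ∎

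By the classification in [Po2], the local c.i. algebras of dimension at most five are
$$\mathbb C[y]/(y^k)\ \ (k\le5),\qquad \mathbb C[y,z]/(y^2,z^2),\qquad \mathbb C[y,z]/(yz,z^2-y^3).\tag{2.1}$$
Their spaces of derivations have dimensions $k-1$, $4$ and $5$. In the last case, for example, the two relations impose three independent conditions on the eight coefficients of the images of $y,z$. Hence $\tau(3)=2$ and $\tau(5)=5$. The algebra $\mathbb C[y]/(y^d)$ shows that $\tau(d)\ge d-1$.

**Lemma 2.** *Let $\mathcal A$ be a locally free sheaf of algebras of rank $d$ on $\mathbb P^n$ whose fibres are c.i. algebras. Choose a fibre $A$ for which $c=\dim\operatorname{Aut}A$ is maximal, either among all fibres or among the local fibres (if there are any). Let $Y$ be the set of points with fibre isomorphic to $A$.*

*Then $Y$ is closed and is locally the zero set of $c$ functions. With the reduced structure on $Y$, the algebra $\mathcal A|_Y$ is associated with a principal $\operatorname{Aut}A$-bundle.*

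*Proof.* Let $\mathfrak B$ be the scheme of commutative unital algebra structures on $\mathbb C^d$ [Po1]. The group $\mathrm{GL}_d$ acts on it, and the orbits are the isomorphism classes.

Complete intersections have unobstructed deformations, so $\mathfrak B$ is smooth at every c.i. algebra. They also deform to the product algebra $\mathbb C^d$, whose orbit $\mathrm{GL}_d/\mathfrak S_d$ is open. So $\mathfrak B$ has dimension $d^2$ at these points. The orbit $O$ of $A$ is therefore smooth of codimension $c$ in the smooth locus of $\mathfrak B$. Near each of its points it is defined by $c$ equations.

A basis of $\mathcal A$ over an open set $U$ gives a morphism $\beta:U\to\mathfrak B$ with $Y\cap U=\beta^{-1}(O)$. Algebras in $\overline O\setminus O$ have automorphism groups of dimension greater than $c$. If $A$ is local, so are they, because being local is the closed condition that the trace form have rank at most one. By the choice of $A$, we get $\beta^{-1}(O)=\beta^{-1}(\overline O)$. This proves the first two claims.

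The principal bundle is $\operatorname{Isom}(A\otimes\mathcal O_Y,\mathcal A|_Y)$, which is locally the pullback of $\mathrm{GL}_d\to O$. ∎

## 3. A Barth-type lemma

The set $Y$ may be singular, reducible and of excess dimension. We need a form of Barth's theorem that allows this. The proof is Deligne's diagonal argument; compare [FL, §9].

**Lemma 3.** *Let $Y\subset\mathbb P^n$ be closed and locally the zero set of $c$ functions, with $n\ge2c+2$. Let $Y'\to Y$ be finite étale, with $Y'$ nonempty and connected. Then $H^2(Y',\mathbb Q)$ is spanned by the hyperplane class $h$.*

*Proof.* We use three standard facts about the perverse $t$-structure [BBD, §§4.1–4.2].

* If $J$ is locally the zero set of $k$ functions on a smooth variety of dimension $N$, then $\mathbb Q_J[N-k]\in{}^pD^{\ge0}$. Here "locally" may be taken in the étale topology.
* If $j$ is quasi-finite, then $Rj_*$ preserves ${}^pD^{\ge0}$.
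* If a variety $U$ is a union of $n+1$ affine open sets and $K\in{}^pD^{\ge0}(U)$, then $H^i_c(U,K)=0$ for $i<-n$. This is Artin vanishing combined with Mayer–Vietoris.

Let $P=\mathbb P^{2n+1}$, with coordinates $(x:x')$. The open set $P^\circ=\{x\ne0,\ x'\ne0\}$ is a $\mathbb C^*$-bundle over $\mathbb P^n\times\mathbb P^n$, with Euler class $\pm(h_1-h_2)$. Let $J$ be its pullback to $Y'\times Y'$.

The map $j:J\to P$ is quasi-finite, and it is finite over $P^\circ$. The linear space $\Delta=\{x=x'\}$ lies in $P^\circ$, and $j^{-1}(\Delta)=Y'\times_YY'$. The complement of $\Delta$ in $P$ is a union of $n+1$ affine open sets. The three facts give
$$H^i_c(P\setminus\Delta,Rj_*\mathbb Q)=0\quad\text{for } i<(2n+1-2c)-n,$$
and hence for $i\le2$. By proper base change over $P^\circ$, the restriction map
$$H^i(J,\mathbb Q)\longrightarrow H^i(Y'\times_YY',\mathbb Q)$$
is bijective for $i=0$ and injective for $i=2$.

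Since $J$ is connected, so is $Y'\times_YY'$. It therefore equals the diagonal, which is open and closed in it.

Now let $\alpha\in H^2(Y',\mathbb Q)$. The class $p_1^*\alpha-p_2^*\alpha$ vanishes on the diagonal, so its pullback to $J$ is zero. By the Gysin sequence it is a multiple of $h_1-h_2$. Restricting to $Y'\times\{\mathrm{pt}\}$ shows that $\alpha\in\mathbb Qh$. ∎

## 4. Splitting from a single surface

In this section $Z$ is a smooth connected projective surface, and $\nu:Z\to\mathbb P^n$ is a morphism with two-dimensional image. Put $h=c_1(\nu^*\mathcal O(1))$, so $h^2>0$. Fix a smooth connected curve $C\subset Z$ with $h\cdot C>0$. We identify Chern characters on $\mathbb P^n$ with rational numbers.

We use Bogomolov's inequality together with its equality case.

> **(B)** A slope-semistable reflexive sheaf $Q$ on $\mathbb P^n$, of rank $r$ and slope $\mu$, satisfies $2\operatorname{ch}_2(Q)\le r\mu^2$. If equality holds, then $Q\cong\mathcal O(\mu)^{\oplus r}$.

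Indeed, by [Na, Theorem IV.4.1], equality implies that $Q$ is locally free and is an iterated extension of projectively flat bundles of slope $\mu$. Since $\mathbb P^n$ is simply connected, these are sums of copies of $\mathcal O(\mu)$. The extensions split because $H^1(\mathcal O)=0$.

**Proposition 4.** *Let $E$ be a vector bundle of rank $r$ on $\mathbb P^n$. Suppose $\nu^*E$ has a full flag of subbundles whose successive quotients are numerically equivalent to $a_1h,\dots,a_rh$, with $a_i\in\mathbb Q$. Then the $a_i$ are integers and $E\cong\bigoplus\mathcal O(a_i)$.*

*Proof.* Let $b_1\ge\dots\ge b_r$ be the $a_i$ in decreasing order. Since $h^2>0$,
$$c_1(E)=\sum b_i,\qquad 2\operatorname{ch}_2(E)=\sum b_i^2.$$

*Step 1: a subsheaf $F\subset E$ of rank $k$ satisfies $\deg F\le b_1+\dots+b_k$.*

The determinant of $F$ gives a nonzero section of $G=(\Lambda^kE)(-\deg F)$. If the inequality fails, then $\nu^*G|_C$ is filtered by line bundles of negative degree, so it has no sections. By semicontinuity, the same holds for $(g\nu)^*G|_C$ for general $g\in\mathrm{PGL}_{n+1}$. Our section then vanishes on the general translate of $\nu(C)$. These translates sweep out a dense subset of $\mathbb P^n$, which is a contradiction.

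*Step 2: comparison of slopes.*

Let $Q_j$ be the Harder–Narasimhan factors of $E$. List their slopes as $\mu_1\ge\dots\ge\mu_r$, each repeated according to the rank. Then $\sum\mu_i=\sum b_i$. Abel summation gives
$$\sum_i\mu_i(b_i-\mu_i)=\sum_{k<r}(\mu_k-\mu_{k+1})\sum_{i\le k}(b_i-\mu_i)\ge0,$$
where the inequality is Step 1 applied to the terms of the filtration. Therefore
$$\sum b_i^2\ge\sum\mu_i^2+\sum(b_i-\mu_i)^2.\tag{4.1}$$
Let $\delta_j\ge0$ be the degree of the codimension two cycle of $Q_j^{\vee\vee}/Q_j$. By (B),
$$\sum b_i^2=\sum_j\bigl(2\operatorname{ch}_2(Q_j^{\vee\vee})-2\delta_j\bigr)\le\sum\mu_i^2-2\sum\delta_j.\tag{4.2}$$
Together, (4.1) and (4.2) force $b_i=\mu_i$, $\delta_j=0$, and equality in (B) for every $Q_j^{\vee\vee}$.

*Step 3: splitting.*

Outside a set of codimension at least three, $E$ is now an iterated extension of the line bundles $\mathcal O(b_i)$. A general plane avoids this set, and on a plane such extensions split. By Horrocks' theorem, a bundle on $\mathbb P^n$ that splits on a plane splits [OSS, Theorem I.2.3.2]. ∎

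The next proposition also recovers the multiplication.

**Proposition 5.** *Let $f$ be a flat cover, $A$ a finite-dimensional algebra, and $H\subset\operatorname{Aut}A$ a connected solvable algebraic subgroup. Suppose that:*

* *the algebra $\nu^*\mathcal A$ is the bundle with fibre $A$ associated with a principal $H$-bundle on $Z$;*
* *for each character $\chi$ of $H$, the associated line bundle is numerically equivalent to $a(\chi)h$ for some $a(\chi)\in\mathbb Q$.*

*Then $R$ is free over $S$, and $\bar R\cong A$.*

*Proof.* Let $T\subset H$ be a maximal torus. The groups $H$ and $T$ have the same characters, and $a$ is additive. So we obtain an algebra grading $A=\bigoplus_{t\in\mathbb Q}A_t$, where $A_t$ is the sum of the weight spaces with $a(\chi)=t$.

By the Lie–Kolchin theorem, $A$ has an $H$-stable full flag $D_1\subset\dots\subset D_d$. Let $\chi_i$ be the character of $D_i/D_{i-1}$, and put $a_i=a(\chi_i)$. Choose $T$-eigenvectors $u_i\in D_i\setminus D_{i-1}$. Then $u_i\in A_{a_i}$.

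The flag induces a flag $\mathcal D_\bullet$ of $\nu^*\mathcal A$. By Proposition 4, $\mathcal A\cong\bigoplus\mathcal O(a_i)$. Thus $R$ is free over $S$, with a basis in degrees $-a_i$. In this basis the structure constant $c_{ij}^k$ is a form of degree $a_k-a_i-a_j$.

Put $\mathcal F^t=\bigoplus_{a_i\ge t}\mathcal O(a_i)$. Forms of negative degree vanish, so $\mathcal F^s\mathcal F^t\subset\mathcal F^{s+t}$. In any fibre of $\mathcal A$, passing to the associated graded algebra keeps exactly the structure constants of degree zero. So does reducing $R$ modulo $(x_0,\dots,x_n)$. Hence
$$\operatorname{gr}_{\mathcal F}(\mathcal A\otimes\mathbb C(p))\cong\bar R\quad\text{for every }p\in\mathbb P^n.\tag{4.3}$$

Now pull both filtrations back to $C$. Let $I_t$ be the set of indices $i$ with $\mathcal F^t\cap\mathcal D_i\ne\mathcal F^t\cap\mathcal D_{i-1}$. It has $\operatorname{rank}\mathcal F^t$ elements. For $i\in I_t$, the corresponding quotient embeds in $\mathcal D_i/\mathcal D_{i-1}$. Taking degrees and dividing by $h\cdot C$ gives
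$$\sum_{a_i\ge t}a_i\le\sum_{i\in I_t}a_i.$$
The two sums have the same number of terms, so $I_t=\{i:a_i\ge t\}$.

At a general point of $C$, identify the fibre with $A$ using the principal bundle, and let $F^t\subset A$ be the fibre of $\mathcal F^t$. Then $F^t$ has a basis consisting of one vector of $D_i\setminus D_{i-1}$ for each $i$ with $a_i\ge t$. Adding the $u_i$ with $a_i<t$ gives a basis of $A$. Thus
$$A=F^t\oplus A_{<t}\quad\text{for all }t.$$
Put $A'_t=F^t\cap A_{\le t}$. Since $A=F^{>t}\oplus A_{\le t}$, we have $F^t=A'_t\oplus F^{>t}$. Both filtrations are multiplicative, so $A'_sA'_t\subset A'_{s+t}$. Thus $F$ is split by an algebra grading, and $\operatorname{gr}_FA\cong A$. Now apply (4.3). ∎

**Lemma 6.** *If $R$ is free over $S$ and $\bar R$ is a c.i. algebra, then $f$ is a weighted complete intersection with $e\le\log_2d$.*

*Proof.* Since $X$ is integral, $\bar R$ is nonnegatively graded with $\bar R_0=\mathbb C$. Take a minimal graded presentation $\bar R=\mathbb C[y_1,\dots,y_e]/(\bar F_1,\dots,\bar F_e)$. As before, $2^e\le d$.

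Lifting the $y_i$ gives a surjection $S[y]\to R$. By flatness, its kernel $I$ satisfies $I/(x)I=(\bar F_1,\dots,\bar F_e)$. By the graded Nakayama lemma, $I$ has $e$ homogeneous generators. It has height $e$, so they form a regular sequence. ∎

## 5. Proofs of Theorems A and B

If $X$ is a local complete intersection, it is Cohen–Macaulay, so $f$ is flat. Each fibre is cut out in $X$ by a regular sequence. Hence the fibres of $\mathcal A$ are c.i. algebras.

**Proof of Theorem A.** Apply Lemma 2, maximizing over all fibres. We obtain an algebra $A$, a closed set $Y$ locally defined by $c\le\tau(d)$ equations, and a principal $\operatorname{Aut}A$-bundle $\mathcal P\to Y$. The group $H=(\operatorname{Aut}A)^\circ$ is solvable by Lemma 1.

Let $Y'$ be a connected component of $\mathcal P/H$. It is finite étale over $Y$, and over $Y'$ the structure group reduces to $H$. Since $\dim Y'\ge n-c\ge2$, we may take $Z$ to be a resolution of an integral closed surface in $Y'$.

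By Lemma 3, every line bundle on $Y'$ has first Chern class in $\mathbb Qh$. So Proposition 5 applies, and Lemma 6 finishes the proof. ∎

**Proof of Theorem B.** The Gaffney–Lazarsfeld theorem [GL] says that a normal cover of $\mathbb P^n$ of degree $d$ has a point of local degree at least $\min(d,n+1)$. Here $n\ge\tau(d)+2\ge d+1$, so some fibre is local.

Apply Lemma 2, maximizing over the local fibres. Construct $H$, $Y'$ and $Z$ as above; this needs only $n-c\ge2$. By Lemma 1(3), the character group of $H$ has rank at most one.

The discriminant of $\mathcal A$ is a nonzero section of $(\det\mathcal A)^{-2}$, and it vanishes on $Y$. Hence $\deg\mathcal A<0$. The character $\det A$ of $H$ has associated line bundle $\nu^*\det\mathcal A$, whose class is a nonzero multiple of $h$. So this character spans the character group over $\mathbb Q$, and every character gives a rational multiple of $h$. Proposition 5 and Lemma 6 now apply.

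Let $d=5$ and $n\ge7=\tau(5)+2$. By (2.1), $\bar R$ is $\mathbb C[y]/(y^5)$ or $\mathbb C[y,z]/(yz,z^2-y^3)$. The first algebra gives type (1). For the second, the automorphisms $(y,z)\mapsto(\lambda^2y,\lambda^3z)$ form a maximal torus, by Lemma 1(3). Maximal tori are conjugate, so after an automorphism the grading of $\bar R$ has $\deg y=2k$ and $\deg z=3k$. This gives type (2).

By Bertini's theorem, smooth examples of the two types are
$$\{y^5=g_{5k}(x)\}\qquad\text{and}\qquad\{yz=g_{5k}(x),\ \ z^2-y^3=g_{6k}(x)\},$$
for general forms of the indicated degrees.

Finally, a finite linear projection of $\mathrm{Gr}(2,5)\subset\mathbb P^9$ is a smooth quintic cover of $\mathbb P^6$. Its algebra $\bar R$ has embedding dimension three and dimension $5<2^3$, so it is not a complete intersection. ∎

Theorem A extends to normal covers with arbitrary singularities in high codimension.

**Corollary 7.** *Put $N=2\tau(d)+2$. Let $f:X\to\mathbb P^n$ be a normal cover of degree $d$, with $n\ge N$. If $X$ is a local complete intersection outside a closed set of codimension greater than $N$, then $f$ is a weighted complete intersection.*

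*Proof.* We use induction on $n$. The case $n=N$ is Theorem A.

For $n>N$, let $X'$ be the preimage of a general hyperplane, say $x_n=0$. By Bertini's theorems it satisfies the hypotheses, so it is a weighted complete intersection. In particular $H^1(\mathcal O_{X'}(k))=0$ for all $k$. Hence $H^1(\mathcal O_X(k-1))\to H^1(\mathcal O_X(k))$ is always surjective. These groups vanish for $k\ll0$ because $X$ is normal, so they vanish for all $k$.

Therefore $R/x_nR$ is the section ring of $X'$. It follows that $R$ is Cohen–Macaulay, hence free over $S$, and that $\bar R$ is a c.i. algebra. Apply Lemma 6. ∎

## 6. Quintic covers and binary sextics

### The construction

In O'Dorney's formulation [OD, §2], resolvent data consist of locally free modules $L$ and $M$, of ranks four and five, with maps
$$\phi:\Lambda^4L\otimes L\to\Lambda^2M,\qquad\theta:\Lambda^5M\xrightarrow{\ \sim\ }(\Lambda^4L)^{\otimes3}.$$
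Write $\mu^\square=\frac12\mu\wedge\mu$. Then $\phi^\square=0$ is the system of five Pfaffian equations of [Bh, C1].

Let $V$ be a rank two bundle on $\mathbb P^n$, and let $s\in H^0(V_6(m))$. The Clebsch–Gordan formula gives $\Lambda^2V_4=V_2\oplus V_6$. This decomposition is familiar from Mukai and Umemura's description of the quintic del Pezzo threefold. Take
$$L=V_2(-m)\oplus\mathcal O(-2m),\qquad M=V_4(-3m).$$
Both $\Lambda^5M$ and $(\Lambda^4L)^{\otimes3}$ equal $\mathcal O(-15m)$, which provides $\theta$. Set
$$\phi=\mathrm{id}\oplus s:\ V_2(-6m)\oplus\mathcal O(-7m)\longrightarrow V_2(-6m)\oplus V_6(-6m).$$
The equation $\phi^\square=0$ defines the scheme
$$X(V,m,s)=\{w\in\operatorname{Tot}V_2(m):(w+s)^\square=0\}.$$

To study it, let $U_{2j}$ be the irreducible representation of $\mathrm{PGL}_2$ of dimension $2j+1$. Put
$$\Gamma=\{\mu\in\Lambda^2U_4=U_2\oplus U_6:\mu^\square=0\}.$$
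This is the cone over $\mathrm{Gr}(2,5)$, consisting of the alternating tensors of rank at most two. It is Gorenstein and smooth away from $0$, with Hilbert series $(1+3t+t^2)/(1-t)^7$.

Under $\Lambda^2U_4\cong\mathfrak{so}(U_4)$, the summand $U_2$ is $\mathfrak{sl}_2$. Every nonzero element of $\mathfrak{sl}_2$ acts on $U_4$ with rank four, so $\Gamma\cap U_2=\{0\}$. Hence the projection $\pi:\Gamma\to U_6$ is finite and flat of degree five. Equivariantly,
$$\mathbb C[\Gamma]=\mathbb C[U_6]\otimes(\mathbb C\oplus U_2^\vee\oplus\mathbb C),\tag{6.1}$$
with generators in degrees $0,1,2$.

The morphism $X(V,m,s)\to\mathbb P^n$ is obtained by twisting $\pi$ by $V$ and $\mathcal O(m)$, and pulling back along $s$. So it is finite and flat of degree five. Since $U_2^\vee\cong U_2$, its sheaf of algebras is
$$\mathcal O\oplus V_2(-m)\oplus\mathcal O(-2m).\tag{6.2}$$

### A normal form

**Lemma 8.** *Let $A$ be a five-dimensional algebra with a linear form $\ell$ such that $\ell(1)=0$ and the pairing $\ell(ab)$ is nondegenerate. Put $W=\ker\ell\cap\ker\operatorname{tr}$. On $W$ define $q(u,v)=\ell(uv)$ and $\kappa(u,v,w)=\ell(uvw)$.*

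*Then $\dim W=3$, the form $q$ is nondegenerate, and $\kappa$ is harmonic for $q$. There is a canonical element $t$ with $A=\mathbb C1\oplus W\oplus\mathbb Ct$. In this decomposition the multiplication is determined by $(q,\kappa)$.*

*Proof.* Write $\operatorname{tr}(a)=\ell(\delta a)$. Since $\ell(1)=0$ and $\ell(\delta)=5$, the elements $1,\delta$ span a nondegenerate plane. Its orthogonal complement is $W$. Put $t=\delta/5-\ell(\delta^2)/50$. Then $\ell(t)=1$ and $\ell(t^2)=0$.

Let $e_1,e_2,e_3$ be an orthonormal basis of $W$. The bases $(1,e_i,t)$ and $(t,e_i,1)$ are dual. So for $w\in W$,
$$0=\operatorname{tr}(w)=\sum_i\kappa(w,e_i,e_i),$$
which says that $\kappa$ is harmonic.

Define $u*v\in W$ by $q(u*v,w)=\kappa(u,v,w)$. For some symmetric form $b$ on $W$,
$$uv=b(u,v)+u*v+q(u,v)t.$$
Expanding the identity $\sum_i\ell((uv)e_i^2)=\sum_i\ell((ue_i)(ve_i))$ gives
$$b(u,v)+(\operatorname{tr}_qb)\,q(u,v)=\sum_iq(u*e_i,v*e_i).$$
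Taking traces determines $\operatorname{tr}_qb$, and then $b$. So all products of two elements of $W$ are determined.

For $i\ne j$ we have $e_ie_j\in\mathbb C1\oplus W$, so $e_i^2e_j=e_i(e_ie_j)$ is determined. Since $t-e_i^2$ is a known element of $\mathbb C1\oplus W$, this determines $te_j$ for every $j$. Finally, $te_i^2=e_i(te_i)$ determines $t^2$. ∎

Apply the lemma to the fibres of $\pi$, taking for $\ell$ the coefficient of the degree two generator in (6.1). The pairing is nondegenerate over $0$ because $\Gamma$ is Gorenstein, and hence everywhere by homogeneity.

The trace vanishes on $U_2^\vee$ by Schur's lemma, so $W=U_2^\vee$ in every fibre. By degrees, $q$ is a constant invariant form $q_0$, and $\kappa$ depends linearly on the point of $U_6$. We obtain an equivariant linear map
$$\gamma:U_6\longrightarrow\{\text{harmonic cubic forms on }U_2^\vee\}$$
between irreducible representations of dimension seven.

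If $\gamma$ were zero, all fibres of $\pi$ would be isomorphic by Lemma 8. But the general fibre is reduced and the fibre over $0$ is not. So $\gamma$ is an isomorphism.

### Proof of Theorem C

(1) For a smooth cover with $n\ge d+1$, the map $f^*:\operatorname{Pic}\mathbb P^n\to\operatorname{Pic}X$ is an isomorphism [La, §3]. So $\omega_{X/\mathbb P^n}\cong\mathcal O_X(k)$ for some $k$.

Duality gives a map $\ell:\mathcal A\to\mathcal O(-k)$ for which $\ell(ab)$ is a perfect pairing. Taking determinants gives $5k=-2\deg\mathcal A>0$. Thus $k=2m$ with $m>0$, and $\ell(1)\in H^0(\mathcal O(-2m))=0$.

The constructions of Lemma 8 now give
$$\mathcal A=\mathcal O\oplus\mathcal W\oplus\mathcal O(-2m),$$
where $(\mathcal W(m),q)$ is an orthogonal bundle of rank three. Its structure group reduces to $\mathrm{SO}_3=\mathrm{PGL}_2$, because $\mathbb P^n$ is simply connected. It lifts to $\mathrm{GL}_2$, because $\operatorname{Br}(\mathbb P^n)=0$. So $(\mathcal W(m),q)\cong(V_2^\vee,q_0)$ for some rank two bundle $V$.

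The form $\kappa$ is a harmonic cubic on $V_2^\vee$ with values in $\mathcal O(m)$. Put $s=\gamma^{-1}(\kappa)\in H^0(V_6(m))$. Then $X$ and $X(V,m,s)$ give two multiplications on the bundle (6.2) with the same $q$ and $\kappa$. By Lemma 8 they agree on every fibre, so they are equal.

(2) Take $m>0$ so large that $V_6(m)$ is globally generated and $H^0(V_2(-m))=0$. The evaluation map
$$\mathbb P^n\times H^0(V_6(m))\to\operatorname{Tot}V_6(m)$$
is smooth. Hence its fibre product with the twisted bundle with fibre $\Gamma\setminus\{0\}$ is a smooth scheme.

Since $V_6$ has rank $7>n$, a general $s$ vanishes nowhere. So $X(V,m,s)$ is the fibre of that smooth scheme over $s$, and it is smooth by generic smoothness. It is connected because (6.2) has only constant sections.

(3) By (1), (2), (6.2) and the Krull–Schmidt theorem, it suffices to show that $V$ splits if and only if $V_2=\operatorname{End}_0V$ splits. One direction is clear.

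If $V_2$ splits, self-duality gives $V_2\cong\mathcal O(a)\oplus\mathcal O\oplus\mathcal O(-a)$ with $a\ge0$. The nondegenerate quadratic form $\det$ is nonzero on some global section. This is clear if $a=0$. If $a>0$, then $\mathcal O(a)$ is orthogonal to $\mathcal O(a)\oplus\mathcal O$ for degree reasons, so the form must be nonzero on the middle summand.

Such a section is a traceless endomorphism of $V$ with nonzero constant determinant. Its two eigenbundles split $V$. ∎
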